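\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\mathbb{R}^N}
\newcommand{\e}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ne}{\mathcal{N}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Scalar Field Equations in Exterior Domains]{On the Multiplicity of Solutions to Scalar Field Equations in Exterior Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the problem
\[
-\Delta u+(1+a(x))u=(1+b(x))|u|^{p-1}u,\qquad u\in H^1_0(\Omega),
\]
where $\Omega$ is $\RN$ or an arbitrary exterior domain, $N\ge2$, $p>1$ is subcritical, and $a$, $b$ decay at a suitable exponential rate. We prove that it has infinitely many solutions, with no symmetry, sign or smallness condition. In particular, in every exterior domain the equation $-\Delta u+u=|u|^{p-1}u$ has sign changing solutions of arbitrarily large energy.
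\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the number of solutions of
\begin{equation}\label{P}\tag{$\mathcal P$}
\begin{cases}
-\Delta u+(1+a(x))u=(1+b(x))|u|^{p-1}u\quad\text{in }\Omega,\\
u\in H^1_0(\Omega).
\end{cases}
\end{equation}
Here $N\ge2$, $p>1$, $p<\frac{N+2}{N-2}$ if $N\ge3$, $\Omega\subset\RN$ is a connected open set with bounded (possibly empty) complement, and $a,b$ vanish at infinity.

Problem \eqref{P} describes standing waves of nonlinear Schr\"odinger and Klein--Gordon equations near an obstacle or a defect. When the data are radial, the variational problem is compact on radial functions and infinitely many solutions exist \cite{S,BL}. Without symmetry, energy can be lost at infinity, and even one solution is hard to find. For $a=b=0$ in an exterior domain there is no ground state. A positive solution of higher energy was obtained by Benci and Cerami \cite{BC} for small obstacles. General obstacles and exponentially decaying coefficients were treated by Bahri and Lions \cite{BaLio}, see also Bahri and Li \cite{BaLi}. Cerami and Pomponio \cite{CP} studied the case in which $a$ and $b$ compete.

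These results leave a natural question: does the infinite multiplicity of the radial case survive when the symmetry is broken? We refer to \cite{C} for a survey and recall the closest contributions. In exterior domains, finitely many positive solutions are produced by a suitable shape of the obstacle \cite{CPa}, and sign changing solutions have been found under symmetry assumptions \cite{CC,CS}. In $\RN$, a finite number of solutions is obtained in \cite{CW}. Infinitely many are obtained in \cite{CDS} when $a$ tends to zero from below, and in \cite{WY,CPS,AW,DWY,MP} when it does so from above. The latter results all use a \emph{slow} decay of $a$ to keep the solutions from escaping. This mechanism is absent for an obstacle or a rapidly decaying coefficient. To our knowledge, the question has remained open in these cases, and for a general exterior domain not even one sign changing solution was known.

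Our purpose is to answer it. The model result is the following.

\begin{theorem}\label{th:ext}
Let $a=b=0$ and let $\RN\setminus\Omega$ have nonempty interior. Then \eqref{P} has a sequence of sign changing solutions whose energies tend to $+\infty$.
\end{theorem}

Nothing is required of the size, shape or regularity of the obstacle. The condition $N\ge2$ is necessary, since on a half-line there is only the zero solution.

For variable coefficients we assume
\begin{itemize}
\item[$(H_1)$] $a,b\in L^\infty(\RN)$, $\inf(1+a)>0$ and $\inf(1+b)>0$;
\item[$(H_2)$] $|a(x)|+|b(x)|\le Ce^{-\gamma|x|}$ for some $\gamma\in(1,2)$;
\item[$(H_3)$] $\int_{\RN}(a^++b^-)\,|x|^{\frac{N-1}2}e^{2|x|}<+\infty$.
\end{itemize}
Both $(H_2)$ and $(H_3)$ hold if $a$ and $b$ are $O(e^{-\gamma'|x|})$ with $\gamma'>2$, in particular if they have compact support. Let $m$ and $m_\infty$ be the least energy levels of \eqref{P} and of its limit problem, defined in Section \ref{se:pre}. For $u\ne0$ define the barycenter
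\[
\beta(u)=\frac1{\|u\|_{p+1}^{p+1}}\int\frac{x}{1+|x|}\,|u|^{p+1}\in B_1.
\]
We call \eqref{P} \emph{flat} if $m=m_\infty$ and every point of $B_1$ is the barycenter of a ground state. This is what happens for the translation invariant problem.

\begin{theorem}\label{th:gen}
Let $(H_1)$--$(H_3)$ hold. Then \eqref{P} has infinitely many solutions. More precisely, either \eqref{P} is flat, and then it has uncountably many positive ground states, or it has a sequence of sign changing solutions whose energies tend to $+\infty$.
\end{theorem}

Our starting point is the idea on which \cite{CP} rests, and which goes back to \cite{BaLi,CPa}: when the coefficients decay fast, the attraction between two distant bumps prevails over the effect of the defect. We use it twice. First, together with the barycenter, it gives a linking at a level where compactness holds, and hence a compact set of solutions of constant sign. Second, the tail of such a solution acts on a distant bump more strongly than $a$ and $b$ do. Seen from far away, the solution therefore behaves like one more bump, with a strength that depends on the direction. We let it replace one bump in a large frame of positive and negative bumps, held together by their mutual forces. The orientation of the frame and the central solution, which may be degenerate, are then selected by the original linking.

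The frame is a variant of the one introduced by Musso, Pacard and Wei \cite{MPW} for the autonomous equation in $\RN$. For that equation, nonsymmetric networks and nondegeneracy are studied in \cite{AMPW,AMW}. We prove directly the properties that we need. Gluing by minimax, without nondegeneracy, is in the spirit of \cite{CR}, and the use of functions that are quadratic at infinity over a compact manifold comes from \cite{CZ}.

Section \ref{se:pre} contains the variational setting and some asymptotic estimates. In Section \ref{se:core} we study the low energy solutions and their stability. Section \ref{se:proofs} contains the construction and the proofs of the theorems.

\section{Preliminaries}\label{se:pre}

We assume $(H_1)$--$(H_3)$ throughout, and adopt these conventions:
\begin{itemize}
\item $H=H^1_0(\Omega)\subset H^1(\RN)$, with norm $\|u\|^2=\int|\nabla u|^2+u^2$;
\item $B_R(y)$ is the open ball of center $y$ and radius $R$, and $B_R=B_R(0)$;
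\item $\zeta:\RN\to[0,1]$ is smooth, vanishes near $\RN\setminus\Omega$ and equals $1$ outside a ball;
\item $c,C,\sigma$ are positive constants that may change from line to line.
\end{itemize}

The solutions of \eqref{P} are the critical points of the $C^2$ functional
\[
I(u)=\frac12\int|\nabla u|^2+(1+a)u^2-\frac1{p+1}\int(1+b)|u|^{p+1},\qquad u\in H.
\]
We put $\Ne=\{u\ne0: I'(u)[u]=0\}$ and $m=\inf_{\Ne}I>0$. Minimizers are solutions, called ground states. If a solution $u$ changes sign, then $u^\pm\in\Ne$, so $I(u)\ge2m$.

Let $I_\infty$ and $m_\infty$ be the same objects for $a=b=0$, $\Omega=\RN$. This limit problem has, up to translations, a unique positive solution $w$. It is radial and decreasing, $I_\infty(w)=m_\infty$, and
\begin{equation}\label{wdecay}
w+|\nabla w|\le C(1+|x|)^{-\frac{N-1}2}e^{-|x|}.
\end{equation}
The kernel of $I''_\infty(w)$ is spanned by $\partial_1w,\dots,\partial_Nw$. See \cite{GNN,K,CGNT} for these facts. We write $w_y=w(\cdot-y)$. Testing with multiples of $\zeta w_y$, $|y|\to\infty$, gives $m\le m_\infty$.

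\begin{lemma}[\cite{BC,BaLio}]\label{le:split}
Let $I(u_n)\to c$ and $I'(u_n)\to0$. Along a subsequence,
\[
u_n=\bar u+\sum_{j=1}^Ju^j(\cdot-y^j_n)+o(1)\ \text{ in }H^1(\RN),\qquad c=I(\bar u)+\sum_{j=1}^JI_\infty(u^j),
\]
where $J\ge0$, $\bar u$ solves \eqref{P}, the $u^j$ are nonzero critical points of $I_\infty$, and $|y_n^j|\to\infty$.
\end{lemma}

The only critical value of $I_\infty$ in $(0,2m_\infty)$ is $m_\infty$. Moreover, by Ekeland's principle, a minimizing sequence on $\Ne$ is within $o(1)$ of a Palais--Smale sequence. We obtain the following.

\begin{corollary}\label{co:ps}
The Palais--Smale condition holds at every level below $m_\infty$, and $m$ is achieved if $m<m_\infty$. If $m=m_\infty$, the condition also holds in $(m_\infty,2m_\infty)$.
\end{corollary}

Let $\Gamma(x)=\Gamma(|x|)$ be the decaying fundamental solution of $-\Delta+1$. The expansions of the Bessel functions give, as $r\to\infty$,
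\begin{equation}\label{Gamma}
\begin{gathered}
\Gamma(r)\sim c\,r^{-\frac{N-1}2}e^{-r},\qquad \Gamma^{(j)}(r)/\Gamma(r)\to(-1)^j,\\
h(r):=-\frac{r\Gamma''(r)}{\Gamma'(r)}=r+\frac{N-1}2+O(1/r).
\end{gathered}
\end{equation}
We close the section with a $C^1$ version of the convolution estimate used in \cite{BaLio,CP}.

\begin{lemma}\label{le:tail}
Let $|g|\le C_0e^{-(1+\sigma)|x|}$. Put $v=\Gamma*g$, $v^R=\Gamma*(g1_{B_R})$ and $F(\omega)=\int e^{\omega\cdot x}g$ for $|\omega|=1$.
\begin{itemize}
\item[a)] For all $R\ge0$, $\ |v-v^R|+|\nabla(v-v^R)|\le Ce^{-|x|-\sigma R/2}$.
\item[b)] As $r\to\infty$,
\[
\frac{v\big((r+s)\omega+\sqrt r\,z\big)}{\Gamma(r)}\longrightarrow F(\omega)\,e^{-s-|z|^2/2}
\]
in $C^1$ on bounded sets of $(s,z)\in\R\times\omega^\perp$.
\end{itemize}
For fixed $C_0,\sigma$, both statements are uniform in $g$ and $\omega$.
\end{lemma}

\begin{proof}
The function $G=e^{|x|}(\Gamma+|\nabla\Gamma|)$ belongs to $L^1+L^\infty$. The left side of a) is at most $C_0e^{-|x|}\int_{|y|>R}G(x-y)e^{-\sigma|y|}dy$, which proves a).

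By a), in b) we may replace $v$ by $v^R$ with $R=r^{1/4}$. Uniformly for $|y|\le R$, and in $C^1$ with respect to $(s,z)$,
\[
|(r+s)\omega+\sqrt r z-y|=r+s+|z|^2/2-\omega\cdot y+o(1).
\]
For $|t|\le2R$, both $\Gamma(r+t)$ and $-\Gamma'(r+t)$ equal $(1+o(1))e^{-t}\Gamma(r)$. Integrating against $g(y)$ gives b).
\end{proof}

If $g$ is radial, then outside $B_R$ the function $v^R$ is a multiple of $\Gamma$, and by b) the factor is $\int_{B_R}e^{x_1}g$. Apply this to $w=\Gamma*w^p$ with $R=|x|/2$. With $c_0=\int e^{x_1}w^p$ we get
\begin{equation}\label{wG}
|w-c_0\Gamma|+|\nabla(w-c_0\Gamma)|\le Ce^{-(1+\sigma)|x|}\qquad\text{for }|x|\ge1.
\end{equation}

\section{Properties of the low energy solutions}\label{se:core}

In this section we suppose that \eqref{P} is not flat. The first statement adapts the linking of \cite[Section 4]{CP}.

\begin{proposition}\label{pr:link}
There exist a compact convex body $D\subset\R^j$ and continuous maps $\psi:D\to H$, $\Theta:H\to\R^j$ such that, with $c_1=\inf_{\Theta^{-1}(0)}I$ and $c_2=\max_DI\circ\psi$:
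\begin{itemize}
\item[a)] $\max_{\partial D}I\circ\psi<c_1$ and $\deg(\Theta\circ\psi,D,0)=1$;
\item[b)] $0<c_1\le c_2<2m$, and the Palais--Smale condition holds at all levels in a neighborhood of $[c_1,c_2]$.
\end{itemize}
\end{proposition}

\begin{proof}
Set $\Theta_1(0)=-1$ and, for $u\ne0$,
\[
\Theta_1(u)=\frac{\int(1+b)|u|^{p+1}}{\int|\nabla u|^2+(1+a)u^2}-1 .
\]
This function is continuous and its zero set is $\Ne$. If $m<m_\infty$, take a ground state $u_0$, $D=[0,T]$ with $T$ large, $\psi(t)=tu_0$ and $\Theta=\Theta_1$. Then $c_1=c_2=m$ and we are done.

Let $m=m_\infty$. Choose $\theta\in B_1$ which is not the barycenter of a ground state, and put
\[
\Theta_2(u)=\int\Big(\frac x{1+|x|}-\theta\Big)|u|^{p+1},\qquad\Theta=(\Theta_1,\Theta_2).
\]
We have $c_1>m_\infty$. Otherwise there would be a minimizing sequence on $\Ne$ with barycenter $\theta$. By Lemma \ref{le:split}, a subsequence either converges to a ground state or equals $\pm w_{y_n}+o(1)$ with $|y_n|\to\infty$. The first case contradicts the choice of $\theta$, and the second gives $|\theta|=1$.

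Fix a unit vector $\omega$ and let $D=[1/T,T]\times\overline{B_2(\omega)}$. For $y\in\partial B_2(\omega)$ and $s\in[0,1]$ define
\[
\psi\big(t,(1-s)y+s\omega\big)=t\,\zeta\,\big((1-s)w_{\rho y}+sw_{\rho\omega}\big).
\]
We fix $T$ so large that, for all large $\rho$, we have $\Theta_1\circ\psi<0$ at $t=1/T$, $\Theta_1\circ\psi>0$ at $t=T$, and $I\circ\psi<m_\infty$ on both these faces. On the lateral face $s=0$, uniformly as $\rho\to\infty$,
\[
I\circ\psi\le m_\infty+o(1),\qquad\beta\circ\psi=y/|y|+o(1).
\]
In particular $(\Theta_2\circ\psi)\cdot y>0$ there. Hence the linear homotopy from $\Theta\circ\psi$ to $(t,x)\mapsto(t-1,x)$ has no zero on $\partial D$. This proves a), which implies $c_1\le c_2$.

By Corollary \ref{co:ps}, it remains to show that $c_2<2m_\infty$. Let $\e_\rho=\int w_{\rho y}^pw_{\rho\omega}$. Since $|y-\omega|=2$, \eqref{wG} gives $c\rho^{-\frac{N-1}2}e^{-2\rho}\le\e_\rho\to0$. For $1\le|y|\le3$, \eqref{wdecay} gives
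\[
\frac{w_{\rho y}^2+|\nabla w_{\rho y}|^2}{\e_\rho}\le\frac{Ce^{2|x|}\rho^{\frac{N-1}2}}{(1+|x-\rho y|)^{N-1}} .
\]
The right side tends to zero locally uniformly and is at most $C(1+|x|)^{\frac{N-1}2}e^{2|x|}$. So, by $(H_3)$, the cut-off and the coefficients raise the energy by at most $o(\e_\rho)$. We now use the inequality
\[
(X+Y)^{p+1}\ge X^{p+1}+Y^{p+1}+p(X^pY+XY^p),\qquad X,Y\ge0
\]
(see \cite[Lemma 2.7]{CPa}). For $t_1,t_2\in[0,T]$ it yields
\begin{multline*}
I\big(\zeta(t_1w_{\rho y}+t_2w_{\rho\omega})\big)\le I_\infty(t_1w)+I_\infty(t_2w)\\
+\Big(t_1t_2-\frac p{p+1}(t_1^pt_2+t_1t_2^p)+o(1)\Big)\e_\rho .
\end{multline*}
Near $(t_1,t_2)=(1,1)$ the bracket is negative. Away from that point the first two terms add up to at most $2m_\infty-c$. Thus $c_2<2m_\infty$ for large $\rho$.
\end{proof}

Let $\K$ be the set of solutions with energy in $[c_1,c_2]$. By Proposition \ref{pr:link} and the minimax principle, $\K$ is compact and nonempty. Since $c_2<2m$, each of its elements is positive or negative in $\Omega$. We place $\K$ in a finite dimensional family of approximate solutions whose tails do not vanish.

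\begin{lemma}\label{le:core}
There are $L^2$-orthonormal functions $\varphi_1,\dots,\varphi_d\in C_c^\infty(\Omega)$ with the following properties, where $Pu=(\int u\varphi_j)_j\in\R^d$.
\begin{itemize}
\item[a)] There is a convex open set $\U\supset\K$ such that $I''(u)[v,v]\ge c\|v\|^2$ for $u\in\U$ and $v\in\ker P$.
\item[b)] There are a bounded open set $\Oo\supset P\K$ and a $C^1$ map $\xi\mapsto u_\xi\in\U$, defined near $\overline\Oo$, such that
\[
Pu_\xi=\xi,\qquad I'(u_\xi)=\sum_j\partial_j\Phi(\xi)\varphi_j,\qquad\text{where }\Phi(\xi)=I(u_\xi).
\]
\item[c)] Uniformly for $\xi\in\overline\Oo$, we have $|u_\xi|\le Ce^{-|x|}$ and, outside a fixed ball, $u_\xi=\Gamma*g_\xi$ with $|g_\xi|\le Ce^{-(1+\sigma)|x|}$. The function $F_\xi(\omega)=\int e^{\omega\cdot x}g_\xi$ is continuous and nowhere zero on $\overline\Oo\times S^{N-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Take an orthonormal basis $(\varphi_j)$ of $L^2(\Omega)$ contained in $C_c^\infty(\Omega)$. If $\|v_d\|=1$ and $v_d$ is orthogonal in $L^2$ to $\varphi_1,\dots,\varphi_d$, then $v_d\rightharpoonup0$. Hence $\int|u|^{p-1}v_d^2\to0$, uniformly for $u$ in the closed convex hull of $\K$, which is compact. So a) holds for large $d$, with $\U$ a small uniform neighborhood of that hull.

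b) By a), $I$ has at most one critical point $u_\xi$ on each fiber $\U\cap P^{-1}(\xi)$. By the implicit function theorem, the set of $\xi$ for which it exists is open and $u_\xi$ is $C^1$ there. This set contains $P\K$. Differentiating $Pu_\xi=\xi$ shows that the Lagrange multipliers are $\partial_j\Phi(\xi)$.

c) The family $\{u_\xi\}$ is compact in $H$ and $p$ is subcritical. By elliptic estimates it is bounded in $L^\infty$ and tends to zero uniformly at infinity. Comparison then gives $|u_\xi|\le C_\kappa e^{-\kappa|x|}$ for each $\kappa<1$. Thus $g_\xi=(-\Delta+1)(\zeta u_\xi)$ satisfies the stated bound, and Lemma \ref{le:tail} a) with $R=0$ gives $|u_\xi|\le Ce^{-|x|}$. Since $g_\xi$ depends continuously on $\xi$ in $L^1_{\rm loc}$, $F$ is continuous.

Let $u_\xi\in\K$. Then $|u_\xi|$ is a positive supersolution of $-\Delta+1+a$. By $(H_2)$, $\Gamma+e^{-3|x|/2}$ is a subsolution outside a large ball. Therefore $|u_\xi|\ge c\Gamma$ there, and $F_\xi$ has no zero by Lemma \ref{le:tail} b). Shrinking $\Oo$ completes the proof.
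\end{proof}

The next result replaces any nondegeneracy assumption on $\K$. It matters that $\e_0$ does not depend on $E$ or $q$.

\begin{proposition}\label{pr:stable}
There exists $\e_0>0$ with the following property. Let $E$ be a finite dimensional Euclidean space, $q$ a nondegenerate quadratic form on $E$, and $B\subset E$ a closed ball centered at $0$ on which $|q|\le\e_0$. Let $R\in C^1(\Oo\times O(N)\times E)$ satisfy
\[
|R|+|\nabla_\xi R|\le\e_0,\qquad\nabla_vR(\xi,A,v)=0\ \text{ for }v\notin B.
\]
Then $\Phi(\xi)+q(v)+R(\xi,A,v)$ has a critical point.
\end{proposition}

\begin{proof}
Fix $\chi\in C^1(H,[0,1])$ with bounded derivative, equal to $1$ on an open set $\mathcal V\supset\K$, and supported in $\U\cap P^{-1}(\Oo')$ for some $\Oo'\Subset\Oo$. On $H\times O(N)\times E$ consider
\[
J(u,A,v)=I(u)+q(v)+\chi(u)R(Pu,A,v).
\]
Let $E=E^+\oplus E^-$ be the spectral splitting of $q$, and let $B^-$ be a large ball of $E^-$. Consider all continuous maps on $D\times B^-$ which agree on the boundary with $(x,v)\mapsto(\psi(x),\mathrm{Id},v)$. If $\e_0$ is small, then $J<c_1-\e_0$ on the image of the boundary. By Proposition \ref{pr:link} a) and degree theory, the image of each such map contains a point with $\Theta(u)=0$ and $v\in E^+$. At this point $J\ge c_1-\e_0$. The minimax principle therefore gives a Palais--Smale sequence $(u_n,A_n,v_n)$ of $J$ at a level in $[c_1-\e_0,c_2+\e_0]$.

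Since $q$ is nondegenerate, $v_n\in B$ for large $n$. Consequently
\[
c_1-4\e_0\le I(u_n)\le c_2+4\e_0,\qquad\|I'(u_n)\|\le C\e_0,
\]
with $C$ depending only on $\chi$ and $P$. If $\e_0$ is small, Proposition \ref{pr:link} b) forces $u_n\in\mathcal V$. There $\chi=1$, so $I'(u_n)\to0$ on $\ker P$. Lemma \ref{le:core} a) then gives $u_n-u_{Pu_n}\to0$. Hence a subsequence converges to a critical point $(u_\xi,A,v)$ of $I(u)+q(v)+R(Pu,A,v)$, and $(\xi,A,v)$ is the required point.
\end{proof}

\section{Proof of the results}\label{se:proofs}

\subsection{A frame in equilibrium}\

Let $\nu=2\sin(\pi/8)<1$ and $\tau=-\Gamma'$. For large $\ell$ define $L=L(\ell)$ by $\tau(L)=\nu\tau(\ell)$. By \eqref{Gamma},
\begin{equation}\label{L}
L-\ell\to\log(1/\nu)>0 .
\end{equation}
Let $n$ be a large integer. As $\ell$ runs through $[n^{1/4},2n^{1/4}]$, the continuous function $n+\nu nL/\ell$ varies by at least $cn^{3/4}$. We fix $\ell$ in this interval so that
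\[
n':=n+\nu nL/\ell\quad\text{is an even integer.}
\]
From now on, all limits are taken as $n\to\infty$, and constants do not depend on $n$.

In $\R^2\times\{0\}\subset\RN$ take two concentric regular octagons with parallel sides and circumradii $r_1=n\ell/\nu$, $r_2=n'\ell/\nu$. Join corresponding vertices by eight spokes, which have length $r_2-r_1=nL$. We call the $16$ vertices \emph{joints}, and the $24$ sides and spokes \emph{struts}. Divide each inner side into $n$ segments of length $\ell$, each spoke into $n$ segments of length $L$, and each outer side into $n'$ segments of length $\ell$. These segments are the \emph{bonds}. Their endpoints are denoted by $x_0,\dots,x_k$, and $n\le k\le Cn$. We translate the figure so that $x_0=0$ lies on an inner side and is not a joint.

Give the sign $\epsilon_i=+1$ to all points of the inner octagon and of the spokes. Along the outer sides let the signs alternate, which is possible because $n'$ is even. Struts meet at angles of at least $3\pi/8$. Hence two points not joined by a bond satisfy
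\begin{equation}\label{far}
|x_i-x_j|\ge2\sin(3\pi/16)\,\ell>1.11\,\ell .
\end{equation}

Consider the function
\[
\mathcal E(y_0,\dots,y_k)=-\frac1{\tau(\ell)}\sum_{\text{bonds }\{i,j\}}\epsilon_i\epsilon_j\Gamma(y_i-y_j).
\]
A bond $\alpha=\{i,j\}$ of length $\ell_\alpha$ carries the tension $t_\alpha=\epsilon_i\epsilon_j\tau(\ell_\alpha)/\tau(\ell)$. It equals $1$ on inner sides, $\nu$ on spokes and $-1$ on outer sides. At a vertex of an octagon, the unit vectors along the two sides add up to $\nu$ times the inward radial unit vector. So the forces balance at each joint, and they clearly balance at the other points. Thus $x=(x_i)$ is a critical point of $\mathcal E$.

Let $X$ be the space of displacements $v=(v_i)$ with $v_0=0$, identified with all displacements modulo translations. Orient each strut. Let $v_\alpha$ be the increment of $v$ along the bond $\alpha$, and let $v_\alpha^\parallel\in\R$ and $v_\alpha^\perp$ be its components along and across the bond. Put
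\[
[v_\alpha]^2=(v_\alpha^\parallel)^2+\ell_\alpha^{-1}|v_\alpha^\perp|^2,\qquad[v]^2=\sum_\alpha[v_\alpha]^2 .
\]
The quadratic term of $\mathcal E(x+v)$ is
\[
q(v)=\frac12\sum_\alpha\frac{t_\alpha}{\ell_\alpha}\Big(|v_\alpha^\perp|^2-h(\ell_\alpha)(v_\alpha^\parallel)^2\Big).
\]
We split $X=X_0\oplus X_1$ and write $v=v^0+v^1$. In $X_0$ the increments are constant along each strut, and in $X_1$ they have zero sum along each strut. The splitting is orthogonal both for $[\,\cdot\,]$ and for $q$. The infinitesimal rotations $(\Lambda x_i)_i$, with $\Lambda$ skew, belong to $X_0$ and to the kernel of $q$. Let $E\supset X_1$ be their $[\,\cdot\,]$-orthogonal complement in $X$, with the Euclidean norm
\[
\|v\|_E^2=\ell^{-1}[v^0]^2+[v^1]^2 .
\]

\begin{lemma}\label{le:frame}
There is $c_*>0$ such that, for large $n$, $\|dq(v)\|_{E^*}\ge c_*\|v\|_E$ for all $v\in E$.
\end{lemma}

\begin{proof}
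With respect to $[\,\cdot\,]$, the eigenvalues of $2q$ on $X_1$ are the numbers $t_\alpha$ and $-t_\alpha h(\ell_\alpha)/\ell_\alpha$, which stay away from zero. It suffices to prove that on $X_0$ the kernel consists of the rotations, and that the other eigenvalues have modulus at least $c/\ell$.

An element $v\in X_0$ is determined by its values $V$ at the joints. Let $V_S$ be the increment of $V$ along the strut $S$, and $\ell_S$ the length of the bonds of $S$. Then $[v]^2\le C|V|^2/n$ and
\[
2n\ell\,q(v)=\tilde q(V):=\sum_S\mu_S\Big(|V_S|^2-(1+h(\ell_S))(V_S^\parallel)^2\Big).
\]
The weights of inner sides, spokes and outer sides are, respectively,
\[
\mu_1=1,\qquad\mu_2=\frac{\nu\ell}L\to\nu,\qquad\mu_3=-\frac{r_1}{r_2}\to-\frac1{1+\nu},
\]
and they satisfy
\begin{equation}\label{mu}
\mu_2(1+\mu_3)=-\nu^2\mu_3 .
\end{equation}
By the min-max characterization of eigenvalues, it is enough to show the following: the kernel of $\tilde q$ on $\R^{16N}$ consists of the infinitesimal rigid motions, and its other eigenvalues stay away from zero. By symmetry, the four classes of displacements below can be treated separately.

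\smallskip\noindent\emph{1. Displacements normal to the plane.} For each of the $N-2$ normal components, the discrete Fourier transform on $\mathbb Z_8$ reduces $\tilde q$ to the matrices
\[
\begin{pmatrix}\mu_2+\kappa_j&-\mu_2\\-\mu_2&\mu_2+\mu_3\kappa_j\end{pmatrix},\qquad\kappa_j=4\sin^2(\pi j/8).
\]
By \eqref{mu} the determinant is $\mu_3\kappa_j(\kappa_j-\nu^2)$. So these matrices, and their limits, have rank one for $j=0,\pm1$ and rank two otherwise. The three null directions are one translation and two rotations.

\smallskip\noindent\emph{2. Planar, $\mathbb Z_8$-equivariant, tangential displacements.} This space has dimension two and contains the rotation. On it $V_S^\parallel=0$ for all $S$. If $V$ vanishes at the outer joints, then $\tilde q(V)\ge c|V|^2$. Hence the second eigenvalue is at least $c$.

\smallskip\noindent\emph{3. Planar, $\mathbb Z_8$-equivariant, radial displacements.} If the inner and outer joints move outward by $s_1$ and $s_2$, then
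\[
-\tilde q/8=\nu^2h(\ell)(s_1^2+\mu_3s_2^2)+\mu_2h(L)(s_2-s_1)^2 .
\]
The entries of this form are $O(\ell)$. By \eqref{mu} its determinant is $\nu^4\mu_3h(\ell)(h(\ell)-h(L))$, which is at least $c\ell$ by \eqref{Gamma} and \eqref{L}. So both eigenvalues have modulus at least $c$.

\smallskip\noindent\emph{4. The orthogonal complement $Y$ of the equivariant planar displacements.} Here $\dim Y=28$. The map $\mathcal R:V\mapsto(V_S^\parallel)_S$, defined on planar displacements, is $\mathbb Z_8$-equivariant and independent of $n$. The vectors orthogonal to its range are the systems of tensions in equilibrium. At each joint exactly three pairwise nonparallel struts meet, so such a system is determined by one of its entries. It is therefore a multiple of the system $(1,\nu,-1)$ found above. It follows that $\mathcal R$ maps $Y$ onto the $21$-dimensional space $Y'$ of vectors with zero mean on each of the three families of struts. Thus $Y_0=Y\cap\ker\mathcal R$ has dimension $7$.

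We can list the elements of $Y_0$. The displacements of the inner octagon which preserve its side lengths to first order form a space of dimension at least $8$, whose equivariant part is spanned by the rotation. Take one orthogonal to the rotation, and give each outer joint the displacement of the corresponding inner joint. Since corresponding sides are parallel, the result lies in $Y_0$. By dimension, all of $Y_0$ arises in this way. Hence on $Y_0$
\[
\tilde q(V)=(1+\mu_3)\sum_{S\text{ inner}}|V_S|^2,
\]
which is uniformly positive definite modulo translations.

On $Y'$ the form $\sum_S\mu_S(1+h(\ell_S))z_S^2$ has all eigenvalues of modulus at least $c\ell$. So the block of $\tilde q$ on $Y\cap Y_0^\perp$ has an inverse of norm $O(1/\ell)$. The mixed block is bounded, because $\mathcal R$ vanishes on $Y_0$. Taking the Schur complement, we see that $\tilde q$ has a bounded inverse on $Y$ modulo translations.
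\end{proof}

\subsection{The finite dimensional reduction}\

We suppose again that \eqref{P} is not flat, and use Lemma \ref{le:core}. The sign of $F_\xi$ is locally constant in $\xi$. We write the argument for $F_\xi>0$. Where $F_\xi<0$, one reverses all the signs $\epsilon_i$ and uses $|u_\xi|$, $|F_\xi|$ in \eqref{F0} and \eqref{f}.

Fix $C_1>0$. We call $y=(y_0,\dots,y_k)$ \emph{admissible} if $y_0=0$ and
\[
\big||y_i-y_j|-\ell\big|<C_1\ \text{ for bonds},\qquad|y_i-y_j|>1.1\,\ell\ \text{ for the other pairs}.
\]
Since $k\le C\ell^4$, powers of $k$ and $\ell$ are absorbed by exponentially small terms after decreasing $\sigma$. We use this without further comment.

\begin{proposition}\label{pr:red}
For large $n$ there is a $C^1$ function $\F(\xi,y)$, defined for $\xi\in\Oo$ and $y$ admissible, with the following properties, uniformly in $(\xi,y)$.
\begin{itemize}
\item[a)] Each critical point of $\F$ gives a sign changing solution of \eqref{P} with energy $\F(\xi,y)$.
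\item[b)] $\F=km_\infty+\Phi(\xi)+o(1)$ and $\nabla_\xi\F=\nabla\Phi(\xi)+o(1)$.
\item[c)] $\nabla_y\F=\nabla_y\F_0+O(e^{-(1+\sigma)\ell})$, where
\begin{equation}\label{F0}
\F_0(\xi,y)=-c_0^2\sum_{\substack{\text{bonds }\{i,j\}\\ i,j\ne0}}\epsilon_i\epsilon_j\Gamma(y_i-y_j)-c_0\sum_{\text{bonds }\{0,i\}}u_\xi(y_i).
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Let $Z_l(x)=x_l\eta(|x|)$, $l=1,\dots,N$, where $\eta(|\cdot|)\in C_c^\infty(B_1)$ is nonnegative and $\int Z_l^2=1$. Then $\int Z_l\partial_{l'}w=-c\,\delta_{ll'}$. Put $Z_{il}=Z_l(\cdot-y_i)$ for $i\ge1$. We look for a critical point of $I$ under the constraints
\begin{equation}\label{constr}
Pu=\xi,\qquad\int uZ_{il}=0\quad\text{for all }i,l,
\end{equation}
close to $W=u_\xi+\sum_{i\ge1}\epsilon_i\zeta w_{y_i}$. Let $H_y\subset H$ be the subspace defined by the homogeneous constraints.

\smallskip\noindent\emph{Step 1: the error.} The summand $W_i$ of $W$ centered at $y_i$ is bounded by $Ce^{-d_i}$, where $d_i=|x-y_i|$. In particular $W$ is bounded in $L^\infty$. Let $\bar p=\min\{p,2\}$. Where $d_i=\min_jd_j$, we have
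\[
\Big||W|^{p-1}W-\sum_j|W_j|^{p-1}W_j\Big|\le Ck^p\sum_{j\ne i}e^{-(\bar p-1)d_i-d_j}\le Ck^p\sum_{j\ne i}e^{-\bar p(d_i+d_j)/2},
\]
and $d_i+d_j\ge\ell-C_1$. The errors caused by $\zeta$, $aw_{y_i}$ and $bw_{y_i}^p$ are $O(e^{-\ell})$ in $L^2$, by $(H_2)$. Since $I'(u_\xi)$ vanishes on $H_y$,
\[
\|I'(W)\|_{H_y^*}\le Ce^{-(1/2+\sigma)\ell}.
\]
The functions $\varphi_j,Z_{il}$ are orthonormal in $L^2$, and $W$ satisfies each constraint up to $O(ke^{-\ell})$. Adding a combination of them, we obtain $\widetilde W$ satisfying \eqref{constr}, with $\|\widetilde W-W\|\le Ck^2e^{-\ell}$.

\smallskip\noindent\emph{Step 2: $I''(W)$ has a uniformly bounded inverse on $H_y$.} Choose smooth functions with $\sum_{i=0}^k\chi_i^2=1$ and $|\nabla\chi_i|\le C/\ell$, such that for $i\ge1$ the function $\chi_i$ equals $1$ on $B_{\ell/4}(y_i)$ and is supported in $B_{\ell/3}(y_i)$. Let
\[
\mathcal L_0=I''(u_\xi)\ \text{ on }H_0=\ker P,\qquad\mathcal L_i=I''_\infty(w_{y_i})\ \text{ on }H_i=\Big\{v:\int vZ_{il}=0\ \forall l\Big\}.
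\]
These forms are uniformly invertible. For $i=0$ this is Lemma \ref{le:core} a). For $i\ge1$, the space $H_i$ is a complement in $H^1(\RN)$ of the kernel of the Fredholm form $\mathcal L_i$.

Let $\phi\in H_y$. Then $\chi_i\phi\in H_i$, so there is $\psi_i\in H_i$ with $\|\psi_i\|\le C\|\chi_i\phi\|$ and $\mathcal L_i[\chi_i\phi,\psi_i]=\|\chi_i\phi\|^2$. On $\operatorname{supp}\chi_i$ the potentials of $I''(W)$ and $\mathcal L_i$ differ uniformly by $o(1)$. Therefore
\[
I''(W)[\phi,\chi_i\psi_i]=\|\chi_i\phi\|^2+o(1)\|\phi\|_{H^1(\operatorname{supp}\chi_i)}\|\psi_i\|.
\]
Each point lies in at most two supports. So $\psi=\sum\chi_i\psi_i\in H_y$ satisfies $\|\psi\|\le C\|\phi\|$ and $I''(W)[\phi,\psi]\ge\frac12\|\phi\|^2$, as required.

\smallskip\noindent\emph{Step 3: proof of a) and b).} For $\|\phi\|\le1$ we have $\|I''(W+\phi)-I''(W)\|\le C\|\phi\|^{\bar p-1}$. The contraction principle in $\widetilde W+H_y$ gives a constrained critical point $u=u(\xi,y)$, unique in a ball of fixed radius about $W$, with
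\begin{equation}\label{phi}
\|u-W\|\le Ce^{-(1/2+\sigma)\ell},\qquad I'(u)=\sum_j\lambda_j\varphi_j+\sum_{i,l}\lambda_{il}Z_{il}.
\end{equation}
The implicit function theorem, applied to this equation together with \eqref{constr}, shows that $u$ is $C^1$ in $(\xi,y)$. Set $\F=I(u)$. Differentiating the constraints, we find
\begin{equation}\label{dF}
\partial_{\xi_j}\F=\lambda_j,\qquad\nabla_{y_i}\F=-\sum_l\lambda_{il}\int Z_{il}\nabla u .
\end{equation}
The matrix $(\int Z_{il}\partial_{l'}u)_{l,l'}$ is close to $-c\,\epsilon_i\mathrm{Id}$. So at a critical point of $\F$ all multipliers vanish, and $u$ solves \eqref{P}. It changes sign, because near $y_i$ it is close to $\epsilon_iw_{y_i}$ and both signs occur. This proves a).

Next, $\lambda_j=I'(u)[\varphi_j]=I'(u_\xi)[\varphi_j]+o(1)$. All interactions are exponentially small, so $I(u)=I(W)+o(1)=\Phi(\xi)+km_\infty+o(1)$. This proves b).

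\smallskip\noindent\emph{Step 4: proof of c).} By local elliptic estimates, $u$ is uniformly bounded and belongs to $H^2_{\rm loc}(\Omega)$. Fix $i\ge1$. Let $\vartheta$ be a cut-off with bounded gradient, radial about $y_i$, equal to $1$ on $B_{\ell/2}(y_i)$ and supported in $B_{\ell/2+1}(y_i)$. We test the equation in \eqref{phi} with $\vartheta\nabla u$ and use \eqref{dF}:
\begin{equation}\label{poh}
-\nabla_{y_i}\F=\mathcal T(u)+\int\frac{|u|^{p+1}}{p+1}\nabla\vartheta+\int\big(au-b|u|^{p-1}u\big)\vartheta\nabla u,
\end{equation}
where
\[
\mathcal T(u)=\int(\nabla u\cdot\nabla\vartheta)\nabla u-\frac12(|\nabla u|^2+u^2)\nabla\vartheta .
\]
On $\operatorname{supp}\vartheta$ we have $|W|+|\nabla W|\le Cke^{-d_i}$ and $e^{-\gamma|x|-2d_i}\le Ce^{-\gamma\ell}$. By $(H_2)$ and \eqref{phi}, the last integral in \eqref{poh} is $O(e^{-(1+\sigma)\ell})$. This is where $\gamma>1$ is essential.

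The other two terms only involve the shell $\Sigma=\{\ell/2<d_i<\ell/2+1\}$, on which $\|u\|_{H^1(\Sigma)}\le\ell^Ce^{-\ell/2}$. So the second term is also $O(e^{-(1+\sigma)\ell})$. Put
\[
\Psi_i=\Gamma*(g_\xi1_{B_{\ell/4}})+c_0\sum_{j\ne0,i}\epsilon_j\Gamma(\cdot-y_j),\qquad U_i=\epsilon_ic_0\Gamma(\cdot-y_i)+\Psi_i .
\]
By \eqref{phi}, \eqref{wG} and Lemma \ref{le:tail} a), $\|u-U_i\|_{H^1(\Sigma)}\le Ce^{-(1/2+\sigma)\ell}$. Hence $\mathcal T(u)=\mathcal T(U_i)+O(e^{-(1+\sigma)\ell})$.

For smooth $U$ we have $\mathcal T(U)=\int(-\Delta U+U)\vartheta\nabla U$. Since $-\Delta\Psi_i+\Psi_i=0$ on $\operatorname{supp}\vartheta$, this gives $\mathcal T(\Psi_i)=0$. Its polarized form, with $(-\Delta+1)\Gamma=\delta_0$, shows that the mixed term of $\mathcal T(U_i)$ is $\epsilon_ic_0\nabla\Psi_i(y_i)$. Finally $\mathcal T(\Gamma(\cdot-y_i))=0$ by symmetry. Thus
\[
\nabla_{y_i}\F=-\epsilon_ic_0\nabla\Psi_i(y_i)+O(e^{-(1+\sigma)\ell}).
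\]
Within the same error we may replace the first term of $\Psi_i$ by $u_\xi$, by Lemma \ref{le:tail} a), and drop all pairs which are not bonds. This is c).
\end{proof}

\subsection{Conclusion}\

\begin{proof}[Proof of Theorem \ref{th:gen}]
If \eqref{P} is flat, the absolute values of its ground states give uncountably many positive ground states. Suppose it is not flat. By Proposition \ref{pr:red} a) and b), it suffices to find a critical point of $\F$ for every large $n$.

\smallskip\noindent\emph{Step 1: coordinates.} Let $\delta\in(0,1)$, to be fixed later. By Lemma \ref{le:core} c) there is a smooth function $f$ on $\R^d\times S^{N-1}$ with
\begin{equation}\label{f}
\big|f(\xi,\omega)-\log(F_\xi(\omega)/c_0)\big|\le\delta^2\qquad\text{on }\overline\Oo\times S^{N-1}.
\end{equation}
Let $\omega_0$ be the direction of the strut through $x_0$. For $A\in O(N)$ put $f_\pm=f(\xi,\pm A\omega_0)$. Define $\bar v=\bar v(\xi,A)\in X_1$ by its increments:
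\begin{itemize}
\item $\bar v_\alpha=f_\pm\omega_0$ on the bond between $0$ and $\pm\ell\omega_0$;
\item $\bar v_\alpha=-\frac{f_++f_-}{n-2}\,\omega_0$ on the other bonds of that strut;
\item $\bar v_\alpha=0$ on all remaining bonds.
\end{itemize}
In other words, the two bonds at the origin are adjusted to the strength of the tail of $u_\xi$ in their directions. Set
\[
y_i(\xi,A,v)=A\big(x_i+\bar v_i(\xi,A)+v_i\big),\qquad v\in E,\quad\|v\|_E<1 .
\]
Each strut has at least $n$ bonds, so
\begin{equation}\label{small}
[v^0_\alpha]\le\sqrt{\ell/n}\,\|v\|_E,\qquad[v_\alpha]\le2\|v\|_E,\qquad[v]^2\le\ell\|v\|_E^2 .
\end{equation}
Hence, before the rotation, each bond vector changes by $O(\sqrt\ell)$ and its length by $O(1)$. Distances along the frame are comparable to Euclidean distances, so all mutual distances change by a factor $1+O(\ell^{-1/2})$. By \eqref{far}, $y$ is admissible, with $C_1$ independent of $n$ and $\delta$.

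For fixed $\xi$, the map $(A,v)\mapsto y\in X$ is a submersion. To see this, let $\Lambda$ be skew and orthogonal to the skew matrices that annihilate the plane of the frame. After multiplication by $A^{-1}$, the derivative along $Ae^{t\Lambda}$ equals $\Lambda x+\Lambda(\bar v+v)$ modulo $X_1\subset E$. Now
\[
[\Lambda x]\ge c\sqrt{n\ell}\,|\Lambda|,\qquad[\Lambda(\bar v+v)]\le C\sqrt\ell\,[\bar v+v]\,|\Lambda|\le C\ell|\Lambda| .
\]
Since $n/\ell\to\infty$, these derivatives span $X$ together with $E$. Therefore every critical point of
\[
\mathcal G(\xi,A,v)=\F\big(\xi,y(\xi,A,v)\big)
\]
gives a critical point of $\F$.

\smallskip\noindent\emph{Step 2: the derivative in $v$.} Put $T=c_0^2\tau(\ell)$. We claim that
\begin{equation}\label{claim}
\|T^{-1}d_v\mathcal G-dq(v)\|_{E^*}\le C\delta^2+o(1)\qquad\text{for }\|v\|_E\le\delta,
\end{equation}
with $C$ independent of $\delta$. By Proposition \ref{pr:red} c), we may replace $\F$ by $\F_0$. Write
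\[
T^{-1}\F_0=\sum_\alpha G_\alpha(v_\alpha),\qquad\mathcal E(x+v)=\sum_\alpha G_\alpha^0(v_\alpha),
\]
and use on each bond the variables $(s,z)=(v_\alpha^\parallel,\ell_\alpha^{-1/2}v_\alpha^\perp)$. By \eqref{Gamma}, $G^0_\alpha\to-t_\alpha e^{-s-|z|^2/2}$ in $C^3$ on bounded sets. For a bond not containing $x_0$ we have $[\bar v_\alpha]\le C/n$, so $|\nabla G_\alpha-\nabla G^0_\alpha|\le C/n$. For the two bonds at $x_0$, Lemma \ref{le:tail} b) and \eqref{f} give $|\nabla G_\alpha-\nabla G^0_\alpha|\le C\delta^2+o(1)$.

Recall that $x$ is a critical point of $\mathcal E$. By Taylor's formula, the functional in \eqref{claim} is thus a sum over the bonds of linear forms in $(s,z)$, of norms
\[
\rho_\alpha\le C[v_\alpha]^2+C/n,
\]
with an additional $C\delta^2+o(1)$ for two of them. By \eqref{small}, its norm in $E^*$ is at most
\[
\Big(\sum_\alpha\rho_\alpha^2\Big)^{1/2}+\sqrt{\ell/n}\,\sum_\alpha\rho_\alpha .
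\]
Again by \eqref{small},
\[
\Big(\sum_\alpha[v_\alpha]^4\Big)^{1/2}\le C\Big(1+\frac\ell{\sqrt n}\Big)\delta^2,\qquad\sqrt{\ell/n}\,\sum_\alpha[v_\alpha]^2\le\frac{\ell^{3/2}}{\sqrt n}\,\delta^2 .
\]
There are $O(n)$ bonds and $n\ge c\ell^4$, so \eqref{claim} follows.

\smallskip\noindent\emph{Step 3: the critical point.} Define $R_0$ and $R_1$ by
\[
\mathcal G=km_\infty+\Phi(\xi)+Tq(v)+R_0(\xi,A)+R_1(\xi,A,v),\qquad R_1(\xi,A,0)=0 .
\]
On $B=\{\|v\|_E\le\delta\}$, \eqref{claim} gives $\|d_vR_1\|_{E^*}\le CT\delta^2$ and $|R_1|\le CT\delta^3$ for large $n$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[3/4,\infty)$. Put
\[
R=R_0+\chi(\|v\|_E/\delta)\,R_1\qquad\text{on }\Oo\times O(N)\times E .
\]
Then $\|d_vR\|_{E^*}\le C_2T\delta^2$, with $C_2$ independent of $\delta$. We now fix $\delta<c_*/(2C_2)$.

On $B$ we have $|Tq|\le CT\ell\to0$. Moreover $\nabla_y\F$ is exponentially small, while $|\partial_\xi y_i|$ is bounded. So Proposition \ref{pr:red} b) gives $|R|+|\nabla_\xi R|\to0$ uniformly. For large $n$, Proposition \ref{pr:stable} applies to the form $Tq$ and yields a critical point $(\xi,A,v)$ of $\Phi+Tq+R$. By Lemma \ref{le:frame},
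\[
c_*\|v\|_E\le\|dq(v)\|_{E^*}\le C_2\delta^2 .
\]
Hence $\|v\|_E<\delta/2$, the cut-off is inactive, and $(\xi,A,v)$ is a critical point of $\mathcal G$. The corresponding solution changes sign and has energy $km_\infty+O(1)$, which tends to $+\infty$ with $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ext}]
Conditions $(H_1)$--$(H_3)$ are trivially satisfied. A ground state at level $m_\infty$, extended by zero, would be a ground state of the limit problem, hence equal to $\pm w_y$ for some $y$. This is impossible, because it vanishes on an open set. So \eqref{P} is not flat, and Theorem \ref{th:gen} applies.
\end{proof}

\end{document}
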